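# Square-root vanishing curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hopkins and Smith conjectured that the maximal Adams–Novikov filtration in the first $n$ stable stems is $n^{1/2+o(1)}$. We prove the upper bound $O(\sqrt n\log n)$ for descent along the quotient of any connective $E_2$-ring by an odd-dimensional class with trivial Hurewicz image. We deduce that $1/2$ is the exact exponent for the stages $X(m)\to X(m+1)$ in the proof of the nilpotence theorem, uniformly in $m$ and in the prime. We also prove the conjectured upper bound for the Adams–Novikov spectral sequence of symplectic cobordism. The conjecture for the sphere itself is not settled here.

## 1. Introduction

The Adams–Novikov spectral sequence governs the shape of the motivic stable stems over $\mathbb C$. As explained in [I, Chapter 6], a class in stem $n$ and filtration $s$ gives a motivic class of weight $(n+s)/2$, and long differentials give elements killed only by high powers of $\tau$. Two global questions follow. How high can the filtration of a surviving class be, and how long can a differential be?

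The nilpotence theorem [DHS] implies that the filtration is $o(n)$. This was observed by Hopkins and Smith; see [Mat] for a proof. They conjectured that the true order of growth is $n^{1/2+o(1)}$ [Bu, Section 2]. Our purpose is to show where this exponent comes from and to establish it in two settings.

### 1.1. Statement of results

Let $R$ be an $E_2$-ring, and let $\chi\in\pi_{2c-1}R$ with $c\ge1$. Write $U$ for the free $E_2$-algebra on $S^{2c-1}$. The class $\chi$ defines an $E_2$-map $U\to R$, and zero defines an augmentation $U\to S$. Set
$$R/\!/\chi=R\otimes_U S,\qquad J=\operatorname{fib}(R\to R/\!/\chi).$$
The tensor powers $J^s$ over $R$ form the Adams tower of $R\to R/\!/\chi$.

**Theorem 1.1.** *There is an absolute constant $C$ with the following property. Let $R$ be a connective $p$-local $E_2$-ring, and suppose that $\chi$ maps to zero in $H_*(R;\mathbb F_p)$. If $n\ge2$ and $s\ge C\sqrt n\log n$, then*
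$$\pi_k(J^s\otimes_RX)\longrightarrow\pi_kX$$
*is zero for all $k\le n$ and all connective $R$-modules $X$.*

Let $X(m)$ be the Thom spectrum over $\Omega SU(m)$, so that $X(1)=S$ and $X(\infty)=MU$. Let $\gamma(n)$ be the largest $X(m+1)$-Adams filtration of a non-zero element of $\pi_kX(m)_{(p)}$, taken over all $k\le n$, all $m$, and all primes $p$.

**Theorem 1.2.** *For all sufficiently large $n$,*
$$\tfrac16\sqrt n\le\gamma(n)\le C\sqrt n\log n.$$
*In particular, $\gamma(n)=n^{1/2+o(1)}$.*

**Theorem 1.3.** *There is an absolute constant $C'$ with the following property. In the Adams–Novikov spectral sequence of any connective $2$-local $MSp$-module, every non-zero homotopy class in a stem at most $n$ has filtration at most $C'\sqrt n\,(\log n)^2$, for $n\ge 2$. The same number bounds the length of every differential with target in these stems.*

At odd primes $MSp$ is complex orientable, so there is nothing to prove.

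### 1.2. Relationship to earlier work

The closest earlier work is Steps II and III of [DHS]. Step II uses finite $X(m)$-modules that have vanishing lines of small slope. Step III descends from these modules to $X(m)$ by proving that a sequence of self-maps is nilpotent. It combines the idea of Nishida [N] with the connection between double loop spaces and Brown–Gitler spectra found by Mahowald [Mah]. We use the same finite modules and the same double loop space.

If the self-maps are treated one at a time, their nilpotence exponents multiply. Our new ingredient is Proposition 2.4, which treats them simultaneously. It rests on a logarithmic bound for the Adams filtration in Brown–Gitler spectra below their top cells. That bound can be read from the resolution in [BG] at $p=2$, but we give a direct proof at all primes.

For $MSp$, we use Ray's elements [Ray] and their description by Kochman [K].

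### 1.3. What remains unknown

Our results fall short of the Hopkins–Smith conjecture for the sphere. At a fixed prime, there are on the order of $\log n$ non-trivial stages between $S$ and $X(\lceil\sqrt n\rceil)$. The class killed at each stage is defined only over the preceding stage, and we do not know how to make the resulting bounds add. Over $MSp$, all the necessary classes exist at once, so the bounds do add.

The lower bound in Theorem 1.2 uses varying primes. We claim no lower bound at a fixed prime or for $MSp$.

### 1.4. Outline and notation

Section 2 contains the main argument, with the proof of Proposition 2.4 postponed to Section 3. Section 4 proves Theorems 1.2 and 1.3.

We use the following conventions.

1. Spectra are $p$-local. We write $H=H\mathbb F_p$, and $A_*$ is the dual Steenrod algebra.
2. The ring $U=\Sigma^\infty_+\Omega^2S^{2c+1}$ is graded by *weight*, with its generator in weight $1$. This is the Snaith weight, not the motivic weight. We write $U(w)$ for the part in weight $w$.
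3. A class or cell of weight $w$ and dimension $k$ has *deficit* $2cw-k$. For a class in $\operatorname{Ext}$, the dimension means the stem.
4. $I$ is the fiber of $U\to S$, and $I^s$ is its $s$-th tensor power over $U$. Thus $J^s=R\otimes_UI^s$.

## 2. The universal example

We first describe the homology of $U$ and of certain subalgebras. We then state the key proposition and deduce Theorem 1.1.

### 2.1. Homology

Write $\Gamma=H_*U$. Its generators are listed in Table 1.

**Table 1. Generators of $\Gamma$, for $j\ge0$**

| element | weight | dimension | deficit |
|---|---|---|---|
| $h_j$ | $p^j$ | $2cp^j-1$ | $1$ |
| $b_j$ | $p^{j+1}$ | $2cp^{j+1}-2$ | $2$ |

We need the following standard facts; see [CLM, Part III], [Mah], and [DHS, Section 3].

**Proposition 2.1.**

1. *For odd $p$, we have $\Gamma=\Lambda[h_0,h_1,\dots]\otimes\mathbb F_p[b_0,b_1,\dots]$. For $p=2$, we have $\Gamma=\mathbb F_2[h_0,h_1,\dots]$ and $b_j=h_j^2$.*
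2. *The classes $h_0$ and $b_0$ are comodule primitives. The coaction on $b_j$ lies in $A_*\otimes\mathbb F_p[b_0,\dots,b_j]$.*
3. *The looped James–Hopf map identifies the comodule algebra $\Gamma/(h_0,b_0)$ with the version of $\Gamma$ in which $c$ is replaced by $pc$. It divides weights by $p$ and preserves deficits.*
4. *The colimit of the comodules $\Gamma(pN)$ under multiplication by $b_0$, with their bottom classes placed in degree zero, is $A_*$.*
5. *Each $U(w)$ is finite, and it is rationally trivial for $w\ge2$.*

Note that the reduced coaction preserves weight and increases deficit.

**Lemma 2.2.** *For each $L\ge0$, there is a map of augmented graded $E_1$-rings $U_L\to U$ with the following properties.*

1. *It is an equivalence in weights less than $p^L$.*
2. *$H_*U_L$ is the subalgebra $\Gamma_L$ generated by $h_j$ and $b_j$ for $j<L$.*
3. *The $U_L$-module $S$ has one cell of deficit zero in each weight $0,\dots,p^L-1$, and no other cells.*

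*Proof.* The bar construction of $U$ is
$$S\otimes_US=\Sigma^\infty_+\Omega S^{2c+1}=\bigoplus_{k\ge0}S^{2ck},$$
with the $k$-th sphere in weight $k$. Let $U_L$ be the cobar construction on the subcoalgebra of weights less than $p^L$. Bar and cobar are inverse equivalences for non-negatively graded objects whose weight zero part is $S$. This gives (1) and (3).

The homology of the bar construction is the coalgebra $\mathbb F_p[t]$ with $t$ primitive. The homology of the subcoalgebra is dual to $\bigotimes_{j<L}\mathbb F_p[y_j]/y_j^p$, where $y_j$ is dual to $t^{p^j}$. In the cobar spectral sequence, $\operatorname{Cotor}^s$ lies entirely in deficit $s$. There is therefore no room for differentials or extensions, and (2) follows. ∎

In the same way, $I$ has one cell of deficit $1$ in each positive weight. Hence the cells of $I^s$ have deficit $s$ and weight at least $s$. Let $I^s[W]$ be the finite subcomplex on the cells of weight at most $W$.

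Define
$$G_j=U\otimes_{U_j}S,\qquad \Phi_j=\operatorname{fib}(U\to G_j).$$
The $U$-module $\Phi_j$ has one cell of dimension $2ck-1$ for each $1\le k<p^j$.

**Lemma 2.3.** *If $W<p^L$ and $u>L+2W/p^{j+1}$, then $I^u[W]\to U$ lifts to $\Phi_j$.*

*Proof.* Since $\Gamma$ is free over $\Gamma_j$, we have $H_*G_j=\Gamma\otimes_{\Gamma_j}\mathbb F_p$. A basis monomial of weight at most $W$ has at most $L$ factors $h_i$ and at most $W/p^{j+1}$ factors $b_i$. Its deficit is thus less than $u$.

By the Hurewicz theorem, $G_j$ has no homotopy of deficit $u$ in these weights. Therefore $I^u[W]\to G_j$ is null. ∎

### 2.2. The key proposition

We say that a finite cell $R$-module is *homologically split* if each inclusion in its cell filtration is injective in homology.

**Proposition 2.4.** *Let $R$ be a connective $E_1$-ring, and let*
$$F_a\to F_{a-1}\to\cdots\to F_0=R$$
*be maps of $R$-modules that are zero in homology. Suppose that $F_a$ is finite and homologically split, with cells of dimension at most $D$, where $D\ge0$. Suppose also that $L\ge1$ and*
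$$W<p^L,\qquad M\ge D+L+2,\qquad 2^{a-L}\ge(M+L)p^L. \tag{2.1}$$
*Then $F_a\otimes I^M[W]\to R\otimes U$ is null as a map of $R\otimes U$-modules.*

The essential feature is that $M$ exceeds $D$ by only a logarithmic amount. The proof is in Section 3.

### 2.3. Proof of Theorem 1.1

The conclusion for $n$ implies the conclusion in lower degrees. We may therefore assume that $n$ exceeds an absolute constant.

Put $W=\lfloor n/c\rfloor$. A cell of $I^s$ of weight $w>W$ has dimension at least $(2c-1)w>n$. In each tensor factor below, we may consequently discard the cells of weight greater than $W$.

If $W<p$, then $U$ vanishes in weights $2,\dots,W$, so $I^2[W]\to U$ is null and we are done. Assume that $p\le W$. Let $L$ be minimal with $p^L>W$. Then
$$p^L\le n^2,\qquad 2^L\le2n.$$

Choose $j$ maximal such that $cp^j\le\sqrt n$, or put $j=0$ if there is no such $j$. In either case $cp^{j+1}>\sqrt n$. The $R$-module
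$$F=R\otimes_U\Phi_j$$
has cells of dimension less than $2\sqrt n$. By Lemma 2.3, the map $R\otimes_UI^u[W]\to R$ lifts to $F$, where
$$u=\lfloor L+2\sqrt n\rfloor+1.$$

We now use the hypothesis on $\chi$. Because $U$ is free, the $E_2$-map $U\to H\otimes R$ is homotopic to one that factors through the augmentation. After base change along $U\to S$, the cell filtration of $\Phi_j$ splits, since there is only one cell in each weight. The map $\Phi_j\to U$ also becomes null, since $U\to S$ factors through $G_j$.

Base change to $H\otimes R$ is monoidal. It follows that the tensor powers $F^i$ are homologically split and that the maps $F^i\to F^{i-1}$ are zero in homology.

Put
$$a=\lceil4\log_2n\rceil,\qquad D=\lceil2a\sqrt n\rceil,\qquad M=D+L+2.$$
For large $n$, we have $M+L\le n/2$. Therefore
$$2^{a-L}\ge n^3/2\ge(M+L)p^L,$$
and Proposition 2.4 applies with $F_i=F^i$.

Since $R$ is an $E_2$-ring, multiplication gives an $E_1$-map $R\otimes U\to R$. Base change along this map shows that
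$$F^a\otimes_R\bigl(R\otimes_UI^M[W]\bigr)\longrightarrow R \tag{2.2}$$
is null as a map of $R$-modules.

Finally, let $s=au+M$, so that $J^s=(J^u)^{\otimes a}\otimes_RJ^M$. For $k\le n$, every element of $\pi_k(J^s\otimes_RX)$ comes from the subcomplexes of weight at most $W$ in these $a+1$ factors. Its image in $\pi_kX$ factors through (2.2) tensored with $X$, and is therefore zero. We have $s=(16+o(1))\sqrt n\log_2n$, uniformly in $p$ and $c$. ∎

## 3. Ext computations

This section proves Proposition 2.4. We first bound the Adams filtration in a single weight of $U$. We then replace $I^M$ by a module whose homology we can control, and apply an Adams spectral sequence for modules.

### 3.1. A single weight

For a comodule $V$, write $\operatorname{Ext}^k(V)$ for $\operatorname{Ext}^k_{A_*}(\mathbb F_p,V)$.

**Lemma 3.1.** *Let $V$ be a comodule in weight zero and non-negative degrees. If $2^k\ge w$, then $\operatorname{Ext}^k(V\otimes\Gamma(w))$ vanishes in every deficit $\delta\ge2$.*

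*Proof.* The comodule $V$ is a union of finite comodules filtered by non-negative suspensions of $\mathbb F_p$. Such a suspension only increases the deficit in which we must examine $\Gamma(w)$. We may thus take $V=\mathbb F_p$ and $\Gamma(w)\ne0$.

Let $\delta_{\max}(w)$ be the largest deficit occurring in $\Gamma(w)$, so $\delta_{\max}(w)\le w$. Put
$$e=\delta_{\max}(w)-\delta+1.$$
We prove that the group vanishes when $e<2^k$, by induction on $k$ and for all $c$ simultaneously. This suffices because $e<w$.

If $k=0$, the stem is below the bottom class, and the claim is clear.

Let $k\ge1$. The weight $w$ is congruent to $0$ or $1$ modulo $p$. Multiplication by $h_0$ identifies $\Gamma(pN)$ with $\Gamma(pN+1)$ and raises deficits by one. So it suffices to treat $w=pN$ and $\delta\ge1$. In this case $e=2N-\delta+1$.

By Proposition 2.1(4), $\Gamma(pN)$ embeds in the cofree comodule
$$\bigcup_{i\ge0}b_0^{-i}\,\Gamma(p(N+i)).$$
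By Proposition 2.1(3), the cokernel has an increasing filtration whose quotients are $\Gamma(N+i)$ for $i\ge1$, with parameter $pc$ and with deficits lowered by $2i$.

Our group is a quotient of $\operatorname{Ext}^{k-1}$ of this cokernel in deficit $\delta-1$. It is enough to show that $\operatorname{Ext}^{k-1}(\Gamma(N+i))$ vanishes in deficit $\delta'=\delta-1+2i$. We have $\delta'\ge2$, and the new value of $e$ satisfies
$$e'\le N+i-\delta'+1\le N-\delta+1\le e/2<2^{k-1}.$$
The induction hypothesis applies. ∎

### 3.2. A replacement for $I^M$

For the rest of this section, assume (2.1).

**Lemma 3.2.** *There is a map of graded $U_L$-modules $Z\to U_L$ with the following properties.*

1. *$H_*Z$ is finite-dimensional in each weight and lies in deficits at least $M$.*
2. *The map $H_*Z\to\Gamma_L$ is an isomorphism in deficits greater than $M$, and also in weights greater than $Mp^L$.*
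3. *If every cell of a finite $U_L$-module $Y$ has deficit $M$, then every map $Y\to U_L$ lifts to $Z$.*

*Proof.* Attach cells to $U_L$ to kill all homotopy of deficit at least $M$. Proceed by increasing weight, and within each weight by increasing dimension. Finitely many cells are needed in each weight, and they all have deficit at least $M-1$. Next take the quotient by the part in weights greater than $Mp^L$. Call the result $Q$, and let $Z$ be the fiber of $U_L\to Q$.

The homotopy of $Q$ vanishes in deficits at least $M$. This proves (3). The homology of $Q$ vanishes in the same range by the Hurewicz theorem, which proves (2).

In weights at most $Mp^L$, the module $Z$ agrees with one whose cells have deficit at least $M$. In higher weights it agrees with $U_L$. Every monomial of weight $w$ in $\Gamma_L$ has deficit at least $2w/p^L$, so (1) holds in those weights too. ∎

Let $\mathcal C$ be the abelian category of $\Gamma_L$-modules in weight-graded $A_*$-comodules. All Ext groups in $\mathcal C$ are taken in weight zero.

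**Lemma 3.3.** *Let $V$ be as in Lemma 3.1. Then*
$$\operatorname{Ext}^k_{\mathcal C}(H_*Z,V\otimes\Gamma)=0$$
*in every stem $d\le D$, for all $k\ge a$.*

*Proof.* Put $T=V\otimes\Gamma$ and
$$K=(b_0,\dots,b_{L-1})^M\,\Gamma_L.$$
By Proposition 2.1(2), $K$ belongs to $\mathcal C$. It lies in deficits at least $2M$, so Lemma 3.2(2) identifies it with a subobject of $H_*Z$. The quotient is finite-dimensional, with weights at most $Mp^L$ and deficits at least $M$. We treat $K$ and the quotient separately.

*The subobject.* The algebra $\Gamma_L$ is free over $\mathbb F_p[b_0,\dots,b_{L-1}]$. A power of the maximal ideal of this polynomial ring has a linear resolution. Hence $K$ has a finite free $\Gamma_L$-resolution of length at most $L$, with generators of weight at most $(M+L)p^L$.

We can find a resolution in $\mathcal C$ with the same bounds. At each stage, cover the syzygy by $\Gamma_L\otimes V'$, where $V'$ is the finite subcomodule generated by a minimal set of module generators. The coaction preserves weight, so $V'$ introduces no new weights. As a module, the next syzygy differs from the minimal one by a free summand on generators in weights that have already occurred. The $L$-th syzygy is free, and we stop there. All generators have deficit at least $2M$.

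Each term has a finite filtration by free modules of rank one on primitive generators. To see this, repeatedly remove a generator of minimal weight and, within that weight, of maximal deficit.

A generator of weight $w$ and deficit $\delta$ in homological degree $\ell\le L$ contributes
$$\operatorname{Ext}^{k-\ell}(V\otimes\Gamma(w))$$
in deficit $\delta-d-\ell$. By (2.1), this deficit is at least $2$, and $2^{k-\ell}\ge w$. The contribution vanishes by Lemma 3.1.

*The quotient.* It is filtered by one-dimensional trivial objects. Consider one of weight $w\le Mp^L$ and deficit $\delta\ge M$.

Resolve this object by modules $\Gamma_L\otimes V_i$, where the $V_i$ are finite comodules. This gives a spectral sequence whose input is comodule Ext with coefficients in $\operatorname{Ext}^*_{\Gamma_L}(\mathbb F_p,T)$.

The group $\operatorname{Ext}^i_{\Gamma_L}(\mathbb F_p,\Gamma_L)$ is zero for $i\ne L$ and one-dimensional for $i=L$. At odd primes, its generator sends the top Koszul class on the $b_j$ to $h_0\cdots h_{L-1}$. At $p=2$, it sends the top Koszul class on the $h_j$ to $1$. In both cases it lowers weight by $p^L-1$ and deficit by $L$.

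Since $\Gamma$ is free over $\Gamma_L$, the comodule $\operatorname{Ext}^*_{\Gamma_L}(\mathbb F_p,T)$ is concentrated in degree $L$. There it is the corresponding shift of $V\otimes\overline\Gamma$, where $\overline\Gamma=\Gamma\otimes_{\Gamma_L}\mathbb F_p$. The contribution of our trivial object is therefore
$$\operatorname{Ext}^{k-L}\bigl(V\otimes\overline\Gamma(w+p^L-1)\bigr)$$
in deficit $\delta-d\ge2$.

By iterating Proposition 2.1(3), this weight of $\overline\Gamma$ is either zero or of the form $\Gamma(w')$, with parameter $p^Lc$ and $w'\le M+1$. Since $2^{k-L}\ge M+1$, Lemma 3.1 applies again. ∎

### 3.3. Proof of Proposition 2.4

Put $B=R\otimes U_L$, with $R$ in weight zero. Homology takes graded $B$-modules to $H_*B$-modules in comodules. The $B$-modules coinduced from $H$-modules realize enough injectives in this category, and maps into them are determined by homology. We thus have the usual Adams resolutions.

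We need only the following consequence. Suppose that a map factors through a composite of $k\ge1$ maps that are zero in homology. If the corresponding $\operatorname{Ext}^k$ vanishes in stem zero, then the map factors through a composite of $k+1$ such maps.

Apply this to
$$g\colon F_a\otimes Z\longrightarrow R\otimes U.$$
By hypothesis, $g$ factors through $a$ maps that are zero in homology. Since $F_a$ is homologically split, the homology of the source is filtered by objects
$$\Sigma^dH_*R\otimes H_*Z,\qquad d\le D.$$
These are induced from $\mathcal C$. Lemma 3.3 with $V=H_*R$ shows that the relevant Ext groups vanish for every $k\ge a$. Hence $g$ factors through arbitrarily long composites of maps that are zero in homology.

Because $W<p^L$, the map $I^M[W]\to U$ is obtained by base change from a map $Y\to U_L$. Here $Y$ is finite, and its cells have deficit $M$ and weight at least $M\ge2$. Lemma 3.2(3) lifts this map to $Z$. It remains to prove that the restriction of $g$ to $F_a\otimes Y$ is null.

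Let $r$ be the number of $B$-cells of $F_a\otimes Y$. By induction on cells, the functor $\operatorname{map}_B(F_a\otimes Y,-)$ takes a composite of $r$ maps that are zero in homology to a map that is zero in homology. The restriction of $g$ therefore has infinite ordinary Adams filtration in $\pi_0P$, where
$$P=\operatorname{map}_B(F_a\otimes Y,R\otimes U).$$

The spectrum $P$ is a finite extension of shifts of $R\otimes U(w)$ with $w\ge2$. By Proposition 2.1(5), it is bounded below and annihilated by a power of $p$. Thus $\tau_{\le0}P$ is a finite extension of $H$-modules, and $\pi_0P$ has no non-zero element of infinite Adams filtration.

So $F_a\otimes Y\to R\otimes U$ is null. Extension of scalars from $U_L$ to $U$ finishes the proof. ∎

## 4. Applications

We will use Theorem 1.1 in the following form. For $s\ge C\sqrt n\log n$ and connective $X$, the map
$$X\longrightarrow(R/J^s)\otimes_RX \tag{4.1}$$
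is injective on homotopy through degree $n$. Its target is connective and has a filtration with $s$ layers
$$(R/\!/\chi)\otimes_RJ^i\otimes_RX,\qquad 0\le i<s.$$

Recall also that an element of $E$-Adams filtration at least $s$ maps to zero in any spectrum with a filtration by $s$ layers that are retracts of $E$-modules.

### 4.1. The Devinatz–Hopkins–Smith tower

*Proof of Theorem 1.2.* The fibration
$$\Omega^2S^{2m+1}\to\Omega SU(m)\to\Omega SU(m+1)$$
identifies $X(m+1)$ with $X(m)/\!/\chi_m$, for a class $\chi_m\in\pi_{2m-1}X(m)$ [Be]. The homology of $X(m)$ is concentrated in even degrees, so the Hurewicz image of $\chi_m$ is zero. The layers in (4.1) are $X(m+1)$-modules, and the upper bound follows.

For the lower bound, take $p\ge7$. By [Rav, Section 6.5], the unit $S\to X(p-1)$ splits, and $\pi_kX(p)$ is torsion-free for $k<2p^2-3$. Consequently $\beta_1\in\pi_{2p^2-2p-2}S$ has positive $X(p)$-Adams filtration.

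Lee and Ravenel proved that $\beta_1^{p^2-p-1}\ne0$ [LR]. Thus $\beta_1^{(p-1)^2}$ is a non-zero element of $\pi_*X(p-1)$. It has filtration at least $(p-1)^2$ and degree less than $2p^4$.

By Bertrand's postulate, we can choose $p$ between $\frac12(n/2)^{1/4}$ and $(n/2)^{1/4}$. For large $n$, this gives $\gamma(n)\ge(p-1)^2\ge\sqrt n/6$. ∎

**Example 4.1.** Take $m=p-1$. The $X(p)$-based Adams spectral sequence of the $p$-local sphere detects every non-zero element of the $n$-stem in filtration $O(\sqrt n\log n)$. At $p=2$, this is descent along $S\to S/\!/\eta$.

### 4.2. Symplectic cobordism

Let $p=2$. Ray constructed classes $\theta_r\in\pi_{4r-3}MSp$, with $\theta_1=\eta$ [Ray]. Put
$$\chi_i=\theta_{2^{i-1}}\in\pi_{2^{i+1}-3}MSp,\qquad i\ge1.$$
These classes have zero Hurewicz image because $H_*MSp$ is even. We use the known fact that $\chi_i$ is detected in Adams filtration one by the class of $\xi_i^2$, modulo decomposables [K]. In particular, the operation dual to $\xi_i^2$ is non-zero on the Thom class in the mapping cone of $\chi_i$.

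Since $MSp$ is an $E_\infty$-ring, we can form the $E_1$-algebra
$$E=\bigotimes_{i\ge1}MSp/\!/\chi_i,$$
with the tensor product taken over $MSp$.

**Lemma 4.2.** *Every $E$-module is a retract of an $MU$-module.*

*Proof.* The spectrum $E$ is of finite type and has even homology. The ring map $E\to H$ therefore sends $H_*E$ into
$$P_*=\mathbb F_2[\xi_1^2,\xi_2^2,\dots]\subset A_*.$$
The cell attached along $\chi_i$ maps to $\xi_i^2$ modulo decomposables of $P_*$. Hence $H_*E\to P_*$ is surjective.

By the Milnor–Moore theorem, $H_*E$ is a sum of even suspensions of $P_*$ as a comodule. The Adams spectral sequence of $E$ is then concentrated in even stems, so $\pi_*E$ is even.

Since $MU$ has only even cells, the unit of $E$ extends to a map $MU\to E$. For an $E$-module $N$, the composite
$$MU\otimes N\to E\otimes N\to N$$
is the required retraction. ∎

*Proof of Theorem 1.3.* Let $J_i$ be the fiber of $MSp\to MSp/\!/\chi_i$. Put
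$$s=\lceil C\sqrt n\log n\rceil,\qquad k=\lceil\log_2(n+3)\rceil.$$
For a connective module $X$, consider
$$X\longrightarrow\Bigl(\bigotimes_{i\le k}MSp/J_i^s\Bigr)\otimes\Bigl(\bigotimes_{i>k}MSp/\!/\chi_i\Bigr)\otimes X,$$
where all tensor products are over $MSp$.

This map is injective on homotopy through degree $n$. For the first $k$ factors, apply (4.1) successively. The remaining factors do not change these groups, because $|\chi_i|>n$ for $i>k$.

Filter the target by the sum of the $k$ filtration indices. There are at most $ks$ layers, and each is an $E$-module. By Lemma 4.2, an element of Adams–Novikov filtration at least $ks$ maps to zero in the target. If its degree is at most $n$, it is therefore zero. Since $ks=O(\sqrt n(\log n)^2)$, this proves the first assertion.

Each stage $X_j$ of the canonical Adams–Novikov tower of $X$ is again a connective $MSp$-module. Applying the first assertion to $X_j$ shows that $X_{j+ks}\to X_j$ is zero on homotopy through degree $n$. Hence no non-zero differential with target in this range has length greater than $ks$. ∎
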